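\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\one{{\mathbf 1}}
\def\mm{{\mathfrak m}}
\def\hh{{\mathfrak h}}
\def\jj{{\mathsf j}}
\DeclareMathOperator{\sgn}{sgn}

\title{Generalized hydrodynamics of the box-ball system to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The box-ball system (BBS) is a cellular automaton whose soliton densities obey, on large scales, the Euler equation of generalized hydrodynamics. There are competing predictions for what lies beyond the leading order. We start the BBS, with any carrier capacity, from a product measure whose density varies smoothly on the scale $N$ and may take any value in $[0,1)$. We prove that at every positive macroscopic time the expectation of each local observable has a pointwise asymptotic expansion in $1/N$ to all orders. The leading term is an equilibrium state with independent soliton components. We also compute the first correction to the soliton densities. It is given by the Navier--Stokes current plus an explicit memory term, as predicted by H\"ubner, Biagetti, De Nardis and Doyon. The proofs rest on an exact formula which locates the microscopic characteristics by counting slots in the initial configuration.
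\end{abstract}

\maketitle

\section{Introduction}

We study the box-ball system BBS$(\ell)$, due to Takahashi and Satsuma \cite{TS} for $\ell=\infty$ and to Takahashi and Matsukidaira \cite{TM} for $\ell<\infty$. A configuration is an element $\eta\in\{0,1\}^{\Z}$ with finitely many $1$'s, called balls. In one time step a carrier of capacity $\ell$ sweeps the lattice from left to right. Its load $W$ vanishes far to the left, and
\[
W(x)=\begin{cases}\min\{W(x-1)+1,\ell\}&\text{if }\eta(x)=1,\\ \max\{W(x-1)-1,0\}&\text{if }\eta(x)=0.\end{cases}
\]
The new configuration is $T_\ell\eta(x)=\eta(x)+W(x-1)-W(x)$. Thus $T_0$ is the identity and $T_1$ is the shift to the right. We write $\eta_s=T_\ell^s\eta$.

This dynamics is linearized by the Kerov--Kirillov--Reshetikhin bijection, by the $10$-elimination \cite{MIT}, and by the slot decomposition \cite{FNRW}. Mucciconi, Sasada, Sasamoto and Suda \cite{MSSS} related the first and the last of these through a carrier with numbered seats. They showed that slots can be recognized by reading the configuration once from left to right, and that slots also linearize BBS$(\ell)$ for finite $\ell$. One of their motivations was generalized hydrodynamics (GHD), the large-scale theory of integrable systems.

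The Euler equation of GHD was derived for hard rods in \cite{BDS}, for BBS$(\infty)$ with solitons of bounded size by Croydon and Sasada \cite{CS}, and recently for the Toda lattice at small density in \cite{AN2}. These results are laws of large numbers. In equilibrium, Gaussian fluctuations are known for a tagged soliton of the BBS \cite{OSS} and for the Toda lattice \cite{AN1}.

The Euler equation should be only the first term of an expansion in $1/N$, where $N$ is the length over which the initial state varies. The following terms have been debated. De Nardis, Bernard and Doyon \cite{DBD} predicted a Navier--Stokes term, and higher gradient terms were proposed in \cite{DD}. H\"ubner, Biagetti, De Nardis and Doyon \cite{HBDD} then argued that the Navier--Stokes term is correct only at time $0^+$ and in linear response. In their theory it is replaced by a term built from the long-range correlations of \cite{DPSY}. They leave the higher orders open, and a heuristic theory of all orders is proposed in \cite{D}. The microscopic evidence comes from hard rods, for which all scattering shifts are equal. There the Navier--Stokes term at time $0^+$ was proved in \cite{BS}, and the corrected equation was derived in \cite{HBDD2,Ku}. For the BBS, diffusive effects were predicted and simulated in \cite{KMP}. We know of no earlier proof of a hydrodynamic expansion to all orders for an interacting deterministic many-body system.

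In this paper the boxes are initially filled independently, site $x$ with probability $p(x/N)$. We obtain the following results.
\begin{enumerate}
\item[(i)] For every local observable $o$, evaluated at site $x$ and time $s$,
\[
\E[o(x,s)]\sim\sum_{j\ge0}N^{-j}\,o_j(x/N,s/N)
\]
with smooth coefficients, see Theorem \ref{thm:all}. No average over space or time is taken. The expansion holds at all positive macroscopic times and for all capacities. Soliton sizes are unbounded, and the density may cross $1/2$.
\item[(ii)] We compute the term of order $1/N$ in the soliton densities, see Theorem \ref{thm:first}. It obeys the equation of \cite{HBDD}, and in general not the Navier--Stokes equation, see Corollary \ref{cor:NS}.
\end{enumerate}
The main tool is Proposition \ref{prop:exact}. It expresses the configuration near a point at time $s$ through $\ell$ short pieces of the initial configuration. These pieces are found one after the other, from left to right, by counting slots. Because slots can be recognized sequentially, the pieces sit at stopping times. The many-body problem thereby becomes a problem about a two-state Markov chain with slowly varying transition probabilities.

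\subsection{Outline}
Section \ref{sec:main} contains the definitions and the statements. In Section \ref{sec:char} we prove the exact formula and describe its macroscopic counterpart. Theorem \ref{thm:all} is proved in Section \ref{sec:all}. Theorem \ref{thm:first} and Corollary \ref{cor:NS} are proved in Section \ref{sec:first}.

\section{Main results}\label{sec:main}

Unless stated otherwise, $2\le\ell<\infty$. The case $\ell=\infty$ will be reduced to this one. Vectors are indexed by $1,\dots,\ell$. We put
\[
M_{kl}=2\min\{k,l\},\qquad \one=(1,\dots,1),\qquad \mathbf c=(1,2,\dots,\ell).
\]
Inside a matrix product, a vector such as $y$ stands for the diagonal matrix with entries $y_k$.

\subsection{Slots and microscopic characteristics}
Every site is called a \emph{$0$-slot}. For $k\ge1$, a $(k-1)$-slot is a \emph{$k$-slot} if its value equals that of the preceding $(k-1)$-slot. Seat $k$ of the carrier in \cite{MSSS} is occupied exactly when the last $(k-1)$-slot holds a ball. So these are the slots of \cite{FNRW}, by \cite[Proposition 2.3]{MSSS}. We only use the definition just given. Put
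\[
\xi_k(x)=x-|\{x'\le x\ ;\ x'\text{ is not a $k$-slot}\}|.
\]
A $k$-slot $x$ has the \emph{label} $\xi_k(x)$. We denote by $\eta^{(k)}(i)$ the value of the $k$-slot with label $i$.

Let $g_k(i)$ be the number of $(k-1)$-slots strictly between the $k$-slots with labels $i$ and $i+1$. Their values alternate, so $g_k(i)$ is odd if and only if $\eta^{(k)}(i)\ne\eta^{(k)}(i+1)$. Hence $\eta^{(k-1)}$ is determined by $\eta^{(k)}$ and $\lfloor g_k/2\rfloor$. We set
\[
\zeta_k=\lfloor g_k/2\rfloor\quad(k<\ell),\qquad \zeta_\ell=g_\ell/2 .
\]
Define the vector $n(x)$ by $\xi(x)=x\one-Mn(x)$, that is,
\begin{equation}\label{eq:n}
2n_k=\xi_{k-1}-2\xi_k+\xi_{k+1}\quad(k<\ell),\qquad 2n_\ell=\xi_{\ell-1}-\xi_\ell .
\end{equation}
The parity rule for $g_k$ gives
\begin{equation}\label{eq:nZ}
n_k(x)=\sum_{i<\xi_k(x)}\zeta_k(i)\qquad\text{if $x$ is a $k$-slot}.
\end{equation}
Thus $n_k$ counts the solitons of size $k$ to the left of $x$, with all sizes $\ge\ell$ counted in $n_\ell$. The same quantities for $\eta_s$ are written $\xi_k(x,s)$ and $n_k(x,s)$. A \emph{block} is an interval from one $\ell$-slot, included, to the next one, excluded.

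\begin{proposition}\label{prop:exact}
Let $s\ge0$ and let $a_\ell$ be an $\ell$-slot of $\eta$. Put $d_{\ell-1}=s$. For $k=\ell-1,\dots,0$ in turn,
\begin{itemize}
\item let $a_k$ be the $d_k$-th $k$-slot of $\eta$ after $a_{k+1}$, with $a_k=a_{k+1}$ if $d_k=0$;
\item if $k\ge1$, let $d_{k-1}$ be the number of $(k+1)$-slots of $\eta$ in $(a_{k+1},a_k]$.
\end{itemize}
Then the following statements hold.
\begin{enumerate}
\item[\rm(i)] The map $a_\ell\mapsto a_0$ is an increasing bijection from the $\ell$-slots of $\eta$ onto those of $\eta_s$. For $1\le k\le\ell$,
\begin{equation}\label{eq:feet}
\xi_k(a_0,s)-ks=\xi_k(a_k),\qquad n_k(a_0,s)=n_k(a_k).
\end{equation}
\item[\rm(ii)] The sequence $\eta_s^{(\ell-1)}$, read from $a_0$ on, equals $\eta^{(\ell-1)}$ read from $a_\ell$ on. The sequence $\zeta_k$ of $\eta_s$, read from $a_0$ on, equals that of $\eta$ read from $a_k$ on.
\item[\rm(iii)] If $\eta$ vanishes on $(-\infty,0]$, then $T_\infty^s\eta=T_\ell^s\eta$ on $(-\infty,\ell s]$.
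\end{enumerate}
\end{proposition}

We call $a_1,\dots,a_\ell$ the \emph{feet} of $a_0$. As an example, take $\ell=2$, $s=1$ and the configuration $\eta=1100111011000110000\dots$ of \cite{MSSS}, which starts at site $1$. Its $1$-slots in $[1,19]$ are $2,4,6,7,10,12,13,15,17,18,19$. Its $2$-slots there are $7,10,13,18,19$. The rule gives
\[
\begin{array}{c|cccccc}
a_2&-1&0&7&10&13&18\\\hline
a_1&0&2&10&12&15&19\\
d_0&1&0&1&0&0&1\\
a_0&1&2&11&12&15&20
\end{array}
\]
The last row lists the $2$-slots of $T_2\eta=00110011011100011000\dots$ in $[1,20]$.

\subsection{Equilibrium states and the Euler equation}
For $p\in[0,1)$ put $\mathsf r=p/(1-p)$ and
\[
\mathsf b_k=(1+\mathsf r+\dots+\mathsf r^{k+1})^{-1},\qquad \mathsf a_k=\mathsf r^{k+1}\mathsf b_k,\qquad q_k=\mathsf a_{k-1}\mathsf b_{k-1}.
\]
The next lemma is a form of a result of \cite{FG}, see also \cite{S}.

\begin{lemma}\label{lem:geo}
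Suppose that the symbols after a $k$-slot are i.i.d.\ Bernoulli$(p)$. Then, from that slot on, $\eta^{(k)}$ is a Markov chain which jumps from $0$ to $1$ with probability $\mathsf a_k$ and from $1$ to $0$ with probability $\mathsf b_k$. The subsequent variables $\lfloor g_j(i)/2\rfloor$, $j\le k$, are independent of this chain and of each other. They are geometric on $\{0,1,\dots\}$ with ratio $q_j$.
\end{lemma}

For $\mathbf p\in[0,1)^\ell$ we define a shift invariant law $\mu_{\mathbf p}$ through its Palm measure, the law seen from a typical $\ell$-slot. Under the Palm measure,
\begin{itemize}
\item $\eta^{(\ell-1)}$ is the stationary chain of Lemma \ref{lem:geo} with $p=p_\ell$, conditioned to repeat its value at the origin;
\item independently, for $k<\ell$, the $\zeta_k(i)$ are i.i.d.\ geometric with ratio $q_k(p_k)$.
\end{itemize}
If all $p_k$ are equal, $\mu_{\mathbf p}$ is a Bernoulli measure. Under the Palm measure, let $Y_k(p_k)$ and $V_k'(p_k)$ be the mean and the variance of $\zeta_k(0)$, and let $V_k(p_k)=\sum_{i\in\Z}\operatorname{Cov}(\zeta_k(0),\zeta_k(i))$. Then
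\begin{equation}\label{eq:Y}
Y_k=\frac{q_k}{1-q_k},\quad V_k=V_k'=Y_k(1+Y_k)\quad(k<\ell),\qquad \frac1{Y_\ell}=\sum_{j=1}^\ell(\mathsf r^j+\mathsf r^{-j}).
\end{equation}

For $y\in[0,\infty)^\ell$ put
\[
G=(M^{-1}+y)^{-1},\qquad \sigma=(1+My)^{-1}\one,\qquad \rho=y\sigma,\qquad\text{so that }\sigma=\one-M\rho .
\]
The matrix $M^{-1}+y$ is positive definite and tridiagonal, with negative entries next to the diagonal. So all $G_{kl}$, and hence all $\sigma_k=G_{k1}/2$, are positive. If $y_k=Y_k(p_k)$, then by \eqref{eq:nZ} the densities of $k$-slots and of $k$-solitons under $\mu_{\mathbf p}$ are $\sigma_k$ and $\rho_k$. With $\sigma_0=1$, the Euler equation of the BBS is \cite{CS,KMP}
\begin{equation}\label{eq:euler}
\partial_t\rho+\partial_uJ(\rho)=0,\qquad J_k=\rho_kv_k,\qquad v_k=\sum_{j=1}^k\frac{\sigma_\ell}{\sigma_{j-1}\sigma_j}.
\end{equation}

From now on we fix a smooth function $p:\R\to[0,1)$ with compact support contained in $[0,\infty)$. Let $y_k^0(u)=Y_k(p(u))$, and let $G^0,\sigma^0,\rho^0$ be the corresponding functions of $u$. Put $h^0(u)=\int_{-\infty}^u\rho^0$ and $\Theta^0(u)=u\one-Mh^0(u)$. Define $\mathcal Z_k$ by $\mathcal Z_k(\Theta_k^0(u))=h_k^0(u)$. As in \cite{CS,DSY}, the Euler equation is solved by an implicit formula.

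\begin{lemma}\label{lem:euler}
The equations $h_k=\mathcal Z_k(\Theta_k)$, $\Theta=u\one-Mh-t\mathbf c$ have a unique solution $h(u,t)$. It is smooth, and $\rho=\partial_uh$ solves \eqref{eq:euler} with initial value $\rho^0$. Define $u_k=u_k(u,t)$ by $\Theta_k^0(u_k)=\Theta_k(u,t)$, and put $u_0=u$. Then
\[
y_k:=\rho_k/\sigma_k=y_k^0(u_k),\qquad \partial_uu_k=\sigma_k/\sigma_k^0(u_k),\qquad D_ku_k=0,
\]
where $D_k=\partial_t+v_k\partial_u$. Moreover,
\begin{equation}\label{eq:macro}
\int_{u_\ell}^{u_{\ell-1}}\sigma^0_{\ell-1}=t,\qquad \int_{u_k}^{u_{k-1}}\sigma^0_{k-1}=\int_{u_{k+1}}^{u_k}\sigma^0_{k+1}\quad(1\le k<\ell).
\end{equation}
In particular, $u_\ell<\dots<u_1<u$ for $t>0$.
\end{lemma}

Below, $y,G,\sigma,v$ without argument are evaluated on this solution at $(u,t)$, and $V_k$, $V_k'$ are evaluated at $p(u_k)$.

\subsection{The expansion to all orders}
Under the initial law, the $\eta(x)$ are independent and $\E[\eta(x)]=p(x/N)$. A \emph{local observable} $o$ is a function of the values at the sites $0,\dots,m-1$, for some $m$, and of the indicators that these sites are $k$-slots, for finitely many $k\le\ell$. We write $o(x,s)$ for $o$ evaluated on $\eta_s(x+\cdot)$.

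\begin{theorem}\label{thm:all}
For every local observable $o$ there are functions $o_j\in C^\infty(\R\times[0,\infty))$, $j\ge0$, with the following property. For every compact $K\subset\R\times(0,\infty)$ and every $Q\ge1$ there is $C$ such that
\begin{equation}\label{eq:expansion}
\Big|\E[o(x,s)]-\sum_{j<Q}N^{-j}o_j\Big(\frac xN,\frac sN\Big)\Big|\le CN^{-Q}
\end{equation}
for all $N$ and all integers $x,s$ with $(x/N,s/N)\in K$. In addition:
\begin{enumerate}
\item[\rm(i)] $o_0(u,t)$ is the expectation of $o$ under $\mu_{(p(u_1),\dots,p(u_\ell))}$.
\item[\rm(ii)] Every $o_j(u,t)$ is determined by the restriction of $p$ to an arbitrarily small neighborhood of $[u_\ell,u_1]$.
\end{enumerate}
The expansion \eqref{eq:expansion} also holds for $\ell=\infty$, with $o_j\in C^\infty(\R\times(0,\infty))$.
\end{theorem}

Already the case $Q=1$ gives local equilibrium at each site, with error $O(1/N)$. By (ii), the coefficients at time $0^+$ depend only on the germ of $p$ at $u$, as in a gradient expansion. The proof gives a recursion for all the $o_j$.

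\begin{remark}\label{rem:infty}
By Proposition \ref{prop:exact} (iii), on a compact subset of $\{t>0\}$ the system BBS$(\infty)$ coincides with BBS$(\ell)$ for any $\ell$ such that $u<\ell t$ on that set. This proves the last assertion of the theorem. The results below apply to BBS$(\infty)$ in the same way.
\end{remark}

\subsection{The first correction}
For $t=s/N$, let $h^N(\cdot,t)$ be the function which equals $n(x,s)/N$ at $u=x/N$ for each $\ell$-slot $x$ of $\eta_s$, and is linear in between. In other words, the solitons of a block are spread uniformly over it. Such a convention matters at order $1/N$. This one treats the two ends of a block alike, in keeping with the reflection symmetry assumed in \cite{HBDD}.

Put $\kappa_k=\sigma_kV_k$, and let $\kappa_k^0(\alpha)$ be its value at the point $(\alpha,0)$. For $t>0$ define
\begin{align}
\Upsilon(\alpha)&=1+(y-y^0(\alpha))\,G^0(\alpha),\notag\\
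\Sigma_{km}(\alpha)&=\sum_jG_{kj}\big(\one_{\{\alpha<u_k\}}-\one_{\{\alpha<u_j\}}\big)\Upsilon_{jm}(\alpha),\label{eq:Sigma}\\
\bar\Sigma_{kl}&=\tfrac12\big(\Sigma_{kl}(u_l+)+\Sigma_{kl}(u_l-)\big),\qquad
\Gamma_{kl}=\sum_m\int_{u_\ell}^{u_1}\Sigma_{km}\Sigma_{lm}\,\kappa^0_m\,d\alpha,\notag\\
\Lambda_{kl}&=\kappa_l\bar\Sigma_{kl}\,\partial_uy_k+\kappa_k\bar\Sigma_{lk}\,\partial_uy_l+\Gamma_{kl}\,\partial_uy_k\,\partial_uy_l .\notag
\end{align}
Define the currents $\jj^{(1)}$ and $\jj^{\rm NS}$ by
\begin{align}
[(1+yM)\jj^{(1)}]_k&=\frac1{\sigma_k}\sum_{l\ne k}G_{kl}(v_k-v_l)\Lambda_{kl},\label{eq:j1}\\
[(1+yM)\jj^{\rm NS}]_k&=-\frac1{2\sigma_k}\sum_lG_{kl}^2\,|v_k-v_l|\,(\kappa_l\,\partial_uy_k-\kappa_k\,\partial_uy_l).\label{eq:jNS}
\end{align}
Formula \eqref{eq:jNS} is the Navier--Stokes current of \cite{DBD}, with $G$ as the dressed scattering kernel. We will see in Section \ref{sec:lin} that, for $k\ne l$, $\Lambda_{kl}$ is the long-range correlation between the normal modes $k$ and $l$, averaged over the two sides of the diagonal. We will also see that \eqref{eq:j1} is the contraction of $\frac12D^2J$ with this correlation. So $\jj^{(1)}$ is the current predicted in \cite{HBDD}.

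\begin{theorem}\label{thm:first}
There is a smooth function $h^{(1)}$ on $\R\times(0,\infty)$ such that, for $f\in C_c^\infty(\R)$ and $s/N\to t>0$,
\begin{equation}\label{eq:h1}
N\int f(u)\big(\E[h^N(u,s/N)]-h(u,s/N)\big)du\longrightarrow\int f(u)h^{(1)}(u,t)\,du .
\end{equation}
For each $k$, the function
\begin{equation}\label{eq:invariant}
[(1+yM)h^{(1)}]_k-\frac{\partial_uy_k}{2\sigma_k}\,\Gamma_{kk}-V_k\bar\Sigma_{kk}
\end{equation}
is constant along the $k$-th characteristics, and
\begin{equation}\label{eq:pde}
\partial_th^{(1)}+DJ(\rho)\,\partial_uh^{(1)}+\jj^{(1)}=0 .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:NS}
Let $\jj^{\rm mem}=\jj^{(1)}-\jj^{\rm NS}$.
\begin{enumerate}
\item[\rm(i)] We have $|\jj^{\rm mem}(u,t)|\le C\,t\sup_{[u_\ell,u_1]}|p'|^2$, where $C$ depends only on $\ell$ and $\sup p$. Thus the Navier--Stokes current is exact at time $0^+$ and in linear response.
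\item[\rm(ii)] For each $\ell\in\{2,3,\dots\}\cup\{\infty\}$ there is a profile $p<1/2$ for which $\partial_u\jj^{\rm mem}\not\equiv0$. For this profile the Navier--Stokes equation gives a wrong term of order $1/N$ in the mean densities.
\end{enumerate}
\end{corollary}

We close this section with the limits of these results. The initial law is a product measure with a smooth profile, and the macroscopic time stays bounded. Beyond the first correction we give a recursion but no closed formula. The multi-color systems discussed in \cite{MSSS} are not treated, since we know no analogue of Proposition \ref{prop:exact} for them.

\section{Microscopic and macroscopic characteristics}\label{sec:char}

\subsection{Proof of Proposition \ref{prop:exact}}
The following lemma is a version of the $10$-elimination \cite{MIT,S}. Its iteration recovers the linearization in \cite[Theorem 2.3]{MSSS}. We include a direct proof.

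\begin{lemma}\label{lem:elim}
Let $1\le\ell\le\infty$. Then $(T_\ell\eta)^{(1)}=T_1T_{\ell-1}\eta^{(1)}$, and $T_\ell$ shifts the sequence $\lfloor g_1/2\rfloor$ one step to the right.
\end{lemma}

\begin{proof}
Say that the carrier is blocked at $x$ if $W(x)=W(x-1)$. The map $T_\ell$ flips exactly the sites where the carrier is not blocked. At a site which is not a $1$-slot, the carrier is not blocked and $W-\eta$ does not change. Along the $1$-slots, $W-\eta$ evolves as the carrier of capacity $\ell-1$ for $\eta^{(1)}$, and the two carriers are blocked together.

Let $x_i$ be the $1$-slot with label $i$. Put $\epsilon_i=1$ if the carrier is blocked at $x_i$, and $\epsilon_i=0$ otherwise. In each maximal run of equal symbols, the blocked sites form a terminal segment which does not contain the first site. Hence the $1$-slots of $T_\ell\eta$ are the sites $x_i+\epsilon_i$, with values $T_{\ell-1}\eta^{(1)}(i)$. Far to the left $x_i=i$ and $\epsilon_i=1$, so $x_i+\epsilon_i$ has label $i+1$.

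The gap $g_1(i)$ changes by $\epsilon_{i+1}-\epsilon_i$. If $g_1(i)$ is even, the two slots have the same value, so $\epsilon_{i+1}\ge\epsilon_i$. If it is odd, their values differ, so $\epsilon_{i+1}=0$ when $\ell\ge2$, while $\epsilon\equiv1$ when $\ell=1$. In all cases $\lfloor g_1(i)/2\rfloor$ is preserved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exact}]
We iterate Lemma \ref{lem:elim}. For $k\le\ell$ we get $\eta_s^{(k)}=T_1^{ks}T_{\ell-k}^s\eta^{(k)}$, and $\lfloor g_k/2\rfloor$ is shifted by $ks$. In particular $\eta^{(\ell-1)}$ and $\zeta_\ell$ are shifted by $\ell s$.

Let $x$ be an $\ell$-slot of $\eta_s$, and put $\theta_k=\xi_k(x,s)-ks$ for $0\le k\le\ell$. Let $a_k$ be the $k$-slot of $\eta$ with label $\theta_k$, so that $a_0=x$. With this definition (ii) holds, and \eqref{eq:feet} follows from \eqref{eq:nZ}. By \eqref{eq:n}, the identities $n_k(x,s)=n_k(a_k)$ read
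\[
\theta_{\ell-1}-\xi_{\ell-1}(a_\ell)=s,\qquad \theta_{k-1}-\xi_{k-1}(a_k)=\xi_{k+1}(a_k)-\theta_{k+1}\quad(1\le k<\ell).
\]
These are the two rules in the statement. As $x$ runs through the $\ell$-slots of $\eta_s$, the label $\theta_\ell$ runs through $\Z$. This proves (i).

For (iii), the configurations $T^s_\infty\eta$ and $T^s_\ell\eta$ have the same $\lfloor g_k/2\rfloor$ for $k\le\ell$. For both, the $\ell$-slots with labels $\le\ell s$ are empty. So they agree up to the $\ell$-slot with label $\ell s$, whose position is at least $\ell s$.
\end{proof}

\subsection{Proofs of Lemmas \ref{lem:geo} and \ref{lem:euler}}

\begin{proof}[Proof of Lemma \ref{lem:geo}]
Consider a two-state chain with jump probabilities $\mathsf a,\mathsf b$, started at $0$. Its first repeat follows $2z$ jumps with probability $(\mathsf{ab})^z(1-\mathsf a)$, and $2z+1$ jumps with probability $(\mathsf{ab})^z\mathsf a(1-\mathsf b)$. The case of a start at $1$ is symmetric. So $z$ is geometric with ratio $\mathsf{ab}$ and is independent of the repeated value. The repeated values form a chain with jump probabilities $\mathsf a(1-\mathsf b)/(1-\mathsf{ab})$ and $\mathsf b(1-\mathsf a)/(1-\mathsf{ab})$. The pair $(\mathsf a_k,\mathsf b_k)$ solves this recursion with initial value $(p,1-p)$.
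\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:euler}]
The $\mathcal Z_k$ are smooth, bounded and nondecreasing. A solution exists by Brouwer's theorem. The matrix $1+\tilde yM$ is invertible for every $\tilde y\ge0$. This gives uniqueness by the mean value theorem, and smoothness by the implicit function theorem.

Put $y_k=\mathcal Z_k'(\Theta_k)=y^0_k(u_k)$. Differentiating, we find $\partial_u\Theta=\sigma$, $\partial_uh=y\sigma$, $\partial_t\Theta=-\hat c$ and $\partial_th=-y\hat c$, where $\hat c=(1+My)^{-1}\mathbf c$. With $\hat c_0=0$, both $\sigma$ and $\hat c$ solve $f_{k-1}-2f_k+f_{k+1}=2y_kf_k$ for $1\le k<\ell$. Also $\sigma_{\ell-1}=(1+2y_\ell)\sigma_\ell$ and $\hat c_{\ell-1}=(1+2y_\ell)\hat c_\ell-1$. Hence the Wronskian $\sigma_{k-1}\hat c_k-\sigma_k\hat c_{k-1}$ equals $\sigma_\ell$ for all $k\le\ell$, and so $\hat c_k=\sigma_kv_k$. This proves \eqref{eq:euler} and the formulas for the derivatives of $u_k$. Finally, \eqref{eq:macro} follows from $h_k(u,t)=h_k^0(u_k)$ by the computation used for Proposition \ref{prop:exact}.
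\end{proof}

\section{Proof of Theorem \ref{thm:all}}\label{sec:all}

We fix $0<t_0<T$ and take $t=s/N\in[t_0,T]$. For $f\in C_c^\infty(\R)$ and $|\lambda|\le\pi$ we study
\[
\Psi(\lambda)=\sum_{x\in\Z}f(x/N)\,e^{i\lambda x}\,\E[o(x,s)] .
\]
We write $\hbar=N^{-1/2}$ and $\lambda=\hbar\varkappa$. First we show that only $|\varkappa|\le N^\delta$ matters. For such $\varkappa$ we then expand $\Psi$ by means of Proposition \ref{prop:exact}.

\subsection{High frequencies}

\begin{lemma}\label{lem:band}
For every $r$ we have $|\Psi(\lambda)|\le C_rN|\varkappa|^{-r}$.
\end{lemma}

\begin{proof}
By translation covariance, $\E[o(x,s)]$ is the expectation of $o(0,s)$ when site $a$ is occupied with probability $p_a=p((a+x)/N)$. This defines a smooth function $\phi(x)$ of $x\in\R$. It is affine in each $p_a$, and locally in $x$ only $O(N)$ of the $p_a$ are not zero. So $\phi^{(r)}$ is a finite sum of terms
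\[
N^{-r}\sum_{b_1,\dots,b_m\text{ distinct}}\ \prod_{i=1}^mp^{(r_i)}\Big(\frac{b_i+x}N\Big)\ \partial_{p_{b_1}}\cdots\partial_{p_{b_m}}\phi,\qquad \sum_ir_i=r .
\]
Fix the $b_i$ with $r_i\ge2$. Each has $O(N)$ possible values, and the corresponding derivative is a difference of two expectations. Let $m'$ be the number of $i$ with $r_i=1$. The sum over the remaining $b_i$ is the expectation of a bounded variable times
\[
\sum_{\text{distinct}}\ \prod_i p'\Big(\frac{b_i+x}N\Big)\frac{\eta(b_i)-p_{b_i}}{p_{b_i}(1-p_{b_i})} .
\]
Since $p\ge0$ has a bounded second derivative, $p'^2\le Cp(1-p)$. Sites with $p_b=0$ therefore do not contribute. By orthogonality, the last display has $L^2$ norm $O(N^{m'/2})$. As $m-m'\le(r-m')/2$, we get $|\phi^{(r)}|\le C_rN^{-r/2}$. Now sum by parts $r$ times.
\end{proof}

\subsection{A Markov procedure}\label{sec:proc}
A $k$-slot is a $j$-slot for every $j\le k$. Therefore, for $j\le k+1$, the $j$-slots to its right are determined by its value $\omega\in\{0,1\}$ and by the subsequent symbols. Note also that the last of $\ell+1$ consecutive zeros is an $\ell$-slot.

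Consider a rule for stopping the sequence $\eta(a+1),\eta(a+2),\dots$. Cut the sites after $a$ into consecutive intervals of length $\ell+1$, and assume that the rule has stopped once $m$ of these were found empty. An example is to stop at the $m$-th $k$-slot. With $\alpha=a/N$ and $\varepsilon=1/N$, the stopped word is $w$ with probability
\[
P_{\alpha,\varepsilon}(w)=\prod_{j=1}^{|w|}p(\alpha+\varepsilon j)^{w_j}\big(1-p(\alpha+\varepsilon j)\big)^{1-w_j}.
\]
We call $P_{\alpha,0}$ the \emph{frozen law}.

\begin{lemma}\label{lem:word}
For every $r$, and every derivative $\partial^{r'}$ of order $r'$ in $(\alpha,\varepsilon)$, we have $\sum_w|w|^r|\partial^{r'}P_{\alpha,\varepsilon}(w)|\le C(1+m)^C$, uniformly in $\alpha$ and $\varepsilon$.
\end{lemma}

\begin{proof}
The derivative is a sum over at most $r'$ marked positions $j\le|w|$. Each term is at most $C|w|^{r'}$ times the product over the unmarked positions. For fixed marks, summing over $w$ gives at most $2^{r'}$ expectations in which the marked symbols are prescribed. Whatever is prescribed, $|w|$ is at most the time $L$ needed to find $m+r'$ empty intervals in the unmodified sequence. So the total is at most $C\,\E[L^{r+2r'}]$, and this is at most $C(1+m)^C$ because $\sup p<1$.
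\end{proof}

The same argument applies when we read backwards from $a$ until an empty interval is met. It shows that the probability that $a$ is an $\ell$-slot with value $\omega$ is a smooth function of $(a/N,1/N)$ with bounded derivatives.

We group the sites $x$ into the blocks of $\eta_s$. By Proposition \ref{prop:exact},
\begin{equation}\label{eq:blocks}
\Psi(\lambda)=\sum_{a_\ell\in\Z}\E\Big[\one_{\{a_\ell\text{ is an $\ell$-slot}\}}\sum_{0\le j<b}f\Big(\frac{a_0+j}N\Big)e^{i\lambda(a_0+j)}o(a_0+j,s)\Big],
\end{equation}
where $b$ is the length of the block which starts at $a_0$. All sites of $\eta$ and $\eta_s$ outside $[0,CN]$ are $\ell$-slots. So only $O(N)$ values of $a_\ell$ contribute, and $b\le CN$.

Let $o$ depend on $m$ sites. To evaluate the inner sum, we need $\eta_s$ on the stretch from $a_0$ to the $m$-th next $\ell$-slot. Let $m_k$ be the number of $k$-slots of $\eta_s$ in this stretch, $a_0$ excluded, so that $m_\ell=m$. Let $w_k$ be the word of $\eta$ from $a_k$ to the $m_k$-th next $k$-slot. By Proposition \ref{prop:exact} (ii), the words $w_\ell,\dots,w_k$ and the values at their feet determine $\eta_s^{(k-1)}$ on the stretch. In particular they determine $m_{k-1}$, and $m_{k-1}\le2|w_k|$.

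All of this can be computed while reading $\eta$ from left to right, in stages $k=\ell-1,\dots,0$. A state of stage $k$ is $(z,\tau,\omega,\mm)$ with $z=(\alpha,\beta)$. Its meaning is as follows.
\begin{itemize}
\item We stand at a $k$-slot with position $N\alpha$ and value $\omega$.
\item We have counted $N\beta$ $(k+1)$-slots since $a_{k+1}$, and $N\tau$ $k$-slots remain until $a_k$.
\item The memory $\mm$ lists the words $w_\ell,\dots,w_{k+1}$ and the values at their feet. Its total length is $|\mm|$.
\end{itemize}
For $k\ge1$ there are two kinds of moves.

\emph{Walking}, when $\tau>0$. Read the word $w$ up to the next $k$-slot, whose value is $\omega'$. Replace $z$ by $z+\Delta/N$, where $\Delta=(|w|,\one_{\{\omega'=\omega\}})$, and $\tau$ by $\tau-1/N$.

\emph{Reading}, when $\tau=0$. Read $w_k$, and let $e$ be the number of $(k-1)$-slots in it. Store $w_k$, and pass to the state of stage $k-1$ with
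\[
(\alpha,\beta,\tau)\quad\text{replaced by}\quad(\alpha+|w_k|/N,\ m_k/N,\ \beta-e/N).
\]
Kill the procedure if $e>N\beta$.

The procedure begins with a reading move for $k=\ell$, from $\alpha=a_\ell/N$ and $\beta=t$. It ends on entering stage $0$, where $a_0/N=\alpha+\tau$. Since $m_k\le e$, it stays in the convex set $\{\beta,\tau\ge0,\ \beta+\tau\le T\}$.

If a $k$-slot is followed by $k+2$ zeros, one of the next two $k$-slots is a $(k+1)$-slot. So for every $c>0$ there is $c'>0$ such that
\begin{equation}\label{eq:ld}
\text{a walk started with $\tau\ge c$ ends with $\beta\ge c'$, except with probability $O(e^{-c'N})$.}
\end{equation}
By \eqref{eq:ld} and Lemma \ref{lem:word}, the probability of being killed is $O(N^{-r})$ for every $r$. We may therefore neglect killing in \eqref{eq:blocks}.

\subsection{Expansion of the procedure}
Let $U$ be a function of the state, of $\varkappa$ and of $N$. We call $U$ \emph{regular} on a set of states if it has a phase $\mathcal S$ and amplitudes $A_0,A_1,\dots$ with the following properties. They are defined on the whole state space and do not depend on $N$.
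\begin{itemize}
\item $\mathcal S$ is a real smooth function of the continuous variables. All its derivatives of positive order are bounded.
\item $A_j$ is smooth in the continuous variables and in $\varkappa$, and has parity $(-1)^j$ in $\varkappa$. Each of its derivatives, including $A_j$ itself, is bounded by a polynomial in $|\varkappa|+|\mm|$.
\item For every $Q$, on the given set, $|U-e^{i\varkappa\mathcal S/\hbar}\sum_{j<Q}\hbar^jA_j|$ is at most $\hbar^Q$ times a polynomial in $|\varkappa|+|\mm|$.
\end{itemize}

Let $\mathcal P$ be the transition operator of one walking move in stage $k$. Under the frozen law, $\omega$ has the transition matrix $\mathsf P=\mathsf P(\alpha)$ of Lemma \ref{lem:geo}. Its second eigenvalue $1-\mathsf a_k-\mathsf b_k$ lies in a compact subset of $[0,1)$. Let $\pi$ be its invariant law. The stationary mean of $\Delta$ is
\[
\bar\Delta(z)=\big(1/\sigma_k^0(\alpha),\ \sigma_{k+1}^0(\alpha)/\sigma_k^0(\alpha)\big),
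\]
and we write $\Phi_\tau$ for the flow of this vector field.

The next lemma uses matched expansions for a rapidly mixing chain, in the spirit of \cite{KYZ}, combined with an oscillating phase.

\begin{lemma}\label{lem:walk}
Let $U^*(z,\omega,\mm)$ be bounded by a polynomial in $|\mm|$. Suppose that it is regular on $\{\beta\ge c\}$ for every $c>0$, with phase $\mathcal S^*$ and amplitudes $A_j^*$. Then $U=\mathcal P^{N\tau}U^*$ is regular on $\{\tau\ge c\}$ for every $c>0$, with phase $\mathcal S=\mathcal S^*\circ\Phi_\tau$. At $\varkappa=0$ its leading amplitude is $(\pi A_0^*)\circ\Phi_\tau$.
\end{lemma}

\begin{proof}
By \eqref{eq:ld} we may replace $U^*$ everywhere by its truncated expansion. After removing the phase, the recursion for $U$ reads $A=\mathcal LA$, where
\[
\mathcal LA(z,\tau,\omega)=\sum_wP_{\alpha,\hbar^2}(w)\,e^{i\varkappa[\mathcal S(z+\hbar^2\Delta,\tau-\hbar^2)-\mathcal S(z,\tau)]/\hbar}A(z+\hbar^2\Delta,\tau-\hbar^2,\omega').
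\]
By Lemma \ref{lem:word} we can expand $\mathcal L\sim\mathsf P+\sum_{j\ge1}\hbar^j\mathcal L_j$. The $\mathcal L_j$ are differential operators in $(z,\tau)$, polynomial in $\varkappa$ with parity $(-1)^j$.

Put $X=(\Delta-\bar\Delta)\cdot\nabla_z\mathcal S$, and let $E_\omega$ be the frozen expectation. Since $\partial_\tau\mathcal S=\bar\Delta\cdot\nabla_z\mathcal S$,
\[
\mathcal L_1A=i\varkappa E_\omega[XA(\omega')],\qquad
\mathcal L_2A=E_\omega\big[(\Delta\cdot\nabla_z-\partial_\tau-\tfrac12\varkappa^2X^2)A(\omega')\big]+\mathsf P_1A .
\]
Here $\mathsf P_1$ is the $\varepsilon$-derivative of the transition matrix, so it annihilates constants. Note that $E_\pi X=0$.

\emph{Outer terms.} We solve $(1-\mathsf P)A_j=\sum_{i=1}^j\mathcal L_iA_{j-i}$. Write $A_j=\bar A_j+A_j^\perp$ with $\bar A_j=\pi A_j$. Then $A_0^\perp=0$, and $A_j^\perp$ is determined by $A_0,\dots,A_{j-1}$, provided that the right-hand side has zero $\pi$-mean. For $j=1$ this condition holds because $E_\pi X=0$. For the same reason, the condition at order $j+2$ does not involve $\bar A_{j+1}$. After substituting $A_{j+1}^\perp$ it becomes
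\begin{equation}\label{eq:transport}
\big(\partial_\tau-\bar\Delta\cdot\nabla_z+\tfrac12\varkappa^2\mathsf v\big)\bar A_j=\text{terms determined by }A_0,\dots,A_{j-1},
\end{equation}
with right-hand side zero for $j=0$. Here $\psi$ solves $(1-\mathsf P)\psi=E_\cdot X$, and
\[
\mathsf v=E_\pi[X^2+2X\psi(\omega')]=E_\pi\big[(X+\psi(\omega')-\psi(\omega))^2\big]\ge0 .
\]
Because $\mathsf v\ge0$, solving \eqref{eq:transport} for $\tau\ge0$ preserves polynomial bounds in $\varkappa$. It also preserves the parity.

\emph{Initial layer.} We add terms $\hbar^jI_j(z,d,\omega)$, where $d=N\tau$ is an integer and $I_j$ decays exponentially in $d$. Put $\tau=\hbar^2d$ in $\mathcal L$ and expand in $\hbar$. This gives
\[
I_j(d)=\mathsf PI_j(d-1)+F_j(d),
\]
where $F_j$ is determined by $I_0,\dots,I_{j-1}$, with coefficients polynomial in $d$. So $F_j$ decays exponentially. We take $\pi I_j(d)=-\sum_{d'>d}\pi F_j(d')$ and $I_j^\perp(0)=A_j^{*\perp}-A_j^\perp|_{\tau=0}$. By the spectral gap, $I_j$ and its derivatives decay exponentially. Finally we solve \eqref{eq:transport} with $\bar A_j|_{\tau=0}=\pi A_j^*-\pi I_j(0)$. This defines $A_j$ and $I_j$ by induction on $j$.

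The sum $\sum_{j<Q+3}\hbar^j(A_j+I_j)$ has the right initial value. It satisfies the recursion up to an error $\hbar^{Q+2}$ times a polynomial at each step. The operator $\mathcal L$ is a contraction in the supremum norm, and there are at most $T\hbar^{-2}$ steps. So the total error is $\hbar^Q$ times a polynomial. For $\tau\ge c$ the $I_j$ are exponentially small. Lastly $\pi I_0=0$, which gives the leading amplitude.
\end{proof}

A reading move also preserves regularity. Indeed, let $U$ be a function on stage $k-1$ which is regular on $\{\tau\ge c\}$ and polynomially bounded in $|\mm|$. Consider its expectation after a reading move from a state with $\beta\ge2c$. Words longer than $cN$ are negligible by Lemma \ref{lem:word}. For the other words we expand $P_{\alpha,\hbar^2}$, the phase and the amplitudes in $\hbar$ around the point $(\alpha,0,\beta)$. The resulting sums over words converge, again by Lemma \ref{lem:word}. So the expectation is regular on $\{\beta\ge2c\}$, with phase $\mathcal S(\alpha,0,\beta)$. At $\varkappa=0$, its leading amplitude is obtained by averaging over $w_k$ with the frozen law.

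The inner sum in \eqref{eq:blocks} is a regular function on stage $0$, with phase $\alpha+\tau$. We go backwards through the stages and obtain, for every $Q$,
\begin{equation}\label{eq:Psi}
\Psi(\lambda)=\sum_{a\in\Z}e^{i\varkappa\mathcal S(a/N,t)/\hbar}\sum_{j<Q}\hbar^jA_j(a/N,t,\varkappa)+O\big(N\hbar^Q(1+|\varkappa|)^{C_Q}\big).
\end{equation}
The flows $\Phi$ reproduce the equations \eqref{eq:macro}. Hence $\mathcal S(\cdot,t)$ is the diffeomorphism $u_\ell\mapsto u$, and the $k$-th word is read at $u_k$. The $A_j$ are smooth for $t\in[0,T]$ and have compact support in the first variable.

By Lemma \ref{lem:geo}, the frozen words produce the Palm measure of $\mu_{\mathbf p}$ with $p_k=p(u_k)$. We write $E^{\rm P}$ for its expectation. Then
\begin{equation}\label{eq:A0}
A_0(u_\ell,t,0)=f(u)\,\sigma_\ell^0(u_\ell)\,E^{\rm P}\Big[\sum_{0\le j<b}o(j)\Big].
\end{equation}

The argument applies equally when the inner sum is replaced by $f(a_0/N)\,\mathfrak o$, where $\mathfrak o$ is a polynomially bounded function of the block. With $\lambda=0$ it gives
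\begin{equation}\label{eq:LLN}
\frac1N\,\E\sum_{\text{blocks}}f(a_0/N)\,\mathfrak o=\int f\,\sigma_\ell\,E^{\rm P}[\mathfrak o]\,du+O(1/N),
\end{equation}
and $E^{\rm P}[\mathfrak o]$ is smooth in $(u,t)$.

\subsection{Fourier inversion}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Choose $f=1$ near the projection of $K$ to the space axis, and put $u=x/N$. Then $\E[o(x,s)]=\frac1{2\pi}\int_{-\pi}^\pi e^{-i\lambda x}\Psi(\lambda)\,d\lambda$. By Lemma \ref{lem:band}, for any $\delta>0$ we may insert a smooth cutoff $\vartheta(\varkappa N^{-\delta})$ with $\vartheta=1$ near $0$. The error is smaller than every power of $N$.

Each of the following steps involves finitely many derivatives and loses a factor $N^{C\delta}$. We therefore fix the order of the expansion first and then take $\delta$ small.

Insert \eqref{eq:Psi}. As a function of $a$, the summand is smooth on the scale $N^{1/2-C\delta}$. By Poisson summation we may replace $\sum_a$ by $N\int du_\ell$. We then change variables to $u'=\mathcal S(u_\ell,t)$, and let $\tilde A_j(u',\varkappa)$ be $A_j$ times the Jacobian $\partial u_\ell/\partial u'$. The $j$-th term becomes $\hbar^j$ times
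\[
\frac1{2\pi\hbar}\iint e^{i\varkappa(u'-u)/\hbar}\tilde A_j(u',\varkappa)\,\vartheta(\varkappa N^{-\delta})\,du'\,d\varkappa\ \sim\ \sum_{r\ge0}\frac{(i\hbar)^r}{r!}\,\partial_{u'}^r\partial_\varkappa^r\tilde A_j(u,0).
\]
To see this expansion, integrate in $u'$ first, which gives rapid decay in $\varkappa/\hbar$, and then use Taylor's formula in the second argument of $\tilde A_j$.

By parity, only the terms with $j+r$ even are nonzero. So the expansion is in powers of $1/N$, and \eqref{eq:expansion} follows. The coefficients are unique, so they do not depend on $f$, $t_0$ or $T$.

The Jacobian is $\sigma_\ell/\sigma_\ell^0(u_\ell)$. Hence \eqref{eq:A0} gives $o_0=\sigma_\ell E^{\rm P}[\sum_{j<b}o(j)]$, which is (i) by the Palm inversion formula. The amplitudes were built by differentiation and by integration along the macroscopic trajectory from $u_\ell$ to $u_1$. This proves (ii). The case $\ell=\infty$ is Remark \ref{rem:infty}.
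\end{proof}

\section{The first correction}\label{sec:first}

\subsection{The linearized Euler equation}\label{sec:lin}
By the proof of Lemma \ref{lem:euler}, $\sigma_kJ_k=\rho_k(\mathbf c-MJ)_k$. We differentiate this identity twice in a direction $\dot\rho$, and put $\chi=(1+yM)\dot\rho$. The result is
\begin{equation}\label{eq:hess}
\begin{aligned}
(1+yM)\,DJ\,\dot\rho&=v\chi,\\
\big[(1+yM)\tfrac12D^2J(\dot\rho,\dot\rho)\big]_k&=\frac1{\sigma_k}\sum_lG_{kl}(v_k-v_l)\chi_k\chi_l .
\end{aligned}
\end{equation}
Thus the $\chi_k$ are the normal modes.

Let $\hh$ solve $\partial_t\hh+DJ(\rho)\partial_u\hh=0$ with
\[
\hh(\alpha,0)=\int_{-\infty}^\alpha(1+y^0M)^{-1}dB .
\]
For the moment $B$ is a smooth function which vanishes near $-\infty$. By \eqref{eq:hess} and $D_ky_k=0$, the equation says that $\varphi_k=[(1+yM)\hh]_k$ is constant along the $k$-th characteristics. Put
\[
S_k=(M\hh)_k(u_k,0)-(M\hh)_k(u,t),\qquad \chi=(1+yM)\partial_u\hh .
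\]
Since $\hh_m(u,t)=\hh_m(u_m,0)+y_mS_m$, we have
\begin{equation}\label{eq:S}
[(1+My)S]_k=\sum_mM_{km}\big(\hh_m(u_k,0)-\hh_m(u_m,0)\big).
\end{equation}

Next, $(1+yM)(1+y^0(\alpha)M)^{-1}=\Upsilon(\alpha)$. This gives $\varphi_j=\int_{-\infty}^{u_j}[\Upsilon\,dB]_j$ and $G\Upsilon(\alpha)=G^0(\alpha)$. Also $M\hh=G\varphi$ at $(u,t)$, and $M\hh(u_k,0)=\int_{-\infty}^{u_k}G^0dB$. Hence
\begin{equation}\label{eq:chi}
S_k=\sum_m\int\Sigma_{km}\,dB_m,\qquad \chi_k=\frac{\sigma_k}{\sigma_k^0(u_k)}B_k'(u_k)+\partial_uy_k\,S_k .
\end{equation}
The second formula follows by differentiating $\varphi_k(u,t)=\varphi_k(u_k,0)$ in $u$.

We also have $D_kS_k=-D_k(M\hh)_k=-\sum_lG_{kl}(v_k-v_l)\chi_l$. The functions $\partial_uy_k/\sigma_k$ and $B_k'(u_k)/\sigma_k^0(u_k)$ depend only on $u_k$. Therefore
\begin{equation}\label{eq:quad}
D_k\Big[\frac{\partial_uy_k}{2\sigma_k}S_k^2+\frac{B_k'(u_k)}{\sigma_k^0(u_k)}S_k\Big]=-\frac1{\sigma_k}\sum_{l\ne k}G_{kl}(v_k-v_l)\chi_k\chi_l .
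\end{equation}

Now let the $B_k$ be independent centered Gaussian processes with independent increments of variance $\kappa_k^0(\alpha)\,d\alpha$. Then $\hh$ is the Gaussian fluctuation field of \cite{DPSY}, and $\E[S_kS_l]=\Gamma_{kl}$. For $k\ne l$, \eqref{eq:chi} shows that $\Lambda_{kl}$ is the average of the two one-sided limits of $\E[\chi_k(u')\chi_l(u)]$ as $u'\to u$. Together with \eqref{eq:hess}, this is the interpretation of $\jj^{(1)}$ announced in Section \ref{sec:main}.

Apply \eqref{eq:quad} to a mollification of $B$ and take expectations. The covariance of the mollified $B_l'$ is an even approximate identity. So $\E[S_kB_l'(u_l)]\to\kappa_l^0(u_l)\bar\Sigma_{kl}$, locally uniformly in $\{t>0\}$. In the limit,
\begin{equation}\label{eq:Dk}
D_k\Big[\frac{\partial_uy_k}{2\sigma_k}\Gamma_{kk}+V_k\bar\Sigma_{kk}\Big]=-[(1+yM)\jj^{(1)}]_k .
\end{equation}

\subsection{Displacement of the feet}
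We condition on $a_\ell$ being an $\ell$-slot. In this subsection $t=s/N$, and $u,u_k$ are the macroscopic points determined by $u_\ell=a_\ell/N$. All limits are locally uniform in $u_\ell$ and $t>0$. As before we neglect killing, and we take $m=1$, so that the words $w_k$ describe the block starting at $a_0$. This block contains $m_k$ $k$-slots. We index them by their initial labels $i$.

Fix $k$. Let $N\alpha_i$ be the position of the $k$-slot of $\eta$ with label $i$, and put
\[
\tilde\zeta(i)=\zeta_k(i)-y_k^0(\alpha_i),\qquad \tilde n_k=\sum_{i\in\text{block}}\tilde\zeta(i),\qquad S_j^N=\Theta_j^0(a_j/N)-\Theta_j(a_0/N,t).
\]

\begin{lemma}\label{lem:disp}
\begin{enumerate}
\item[\rm(i)] The variables $\sqrt N S^N$ and $\sqrt N(a_j/N-u_j)$, $0\le j<\ell$, have bounded moments of every order. They converge in law jointly with the words, and in the limit they are independent of the words. The limit of $\sqrt NS^N$ is $S$.
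\item[\rm(ii)] $N\,\E[S_k^N\tilde n_k]\to\frac12(V_k+V_k')\,\Sigma_{kk}(u_k+)\,E^{\rm P}[m_k]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta(a)=n(a)/N-h^0(a/N)$. Let $\omega_a\in\{0,1\}^\ell$ list the values of the last $j$-slots at or before $a$, for $0\le j<\ell$. This is the carrier with seat numbers of \cite{MSSS}. It is a Markov chain which is reset by $\ell$ zeros, and $n(a)-n(a-1)$ is a function of $(\omega_{a-1},\eta(a))$. Solving the Poisson equation of the frozen chain, we get
\begin{equation}\label{eq:mart}
N\delta(a)=\mathcal M(a)-\mathfrak g(a/N,\omega_a)+\mathfrak d(a).
\end{equation}
Here $\mathcal M$ is a martingale with bounded increments and $\mathfrak g$ is smooth. The term $\mathfrak d(a)$ is, up to $O(1/N)$, a sum of $O(N)$ terms $N^{-1}\mathfrak f(a'/N,\omega_{a'-1})$ with $\mathfrak f$ smooth. By the law of large numbers it converges uniformly to a deterministic function of $a/N$.

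Under a frozen law, $(1+y^0M)(n-\rho^0a)$ has the same increments as $n-y^0\xi$. By \eqref{eq:nZ}, the components of the latter are the centered partial sums of the $\zeta_j$. By Lemma \ref{lem:geo}, $\zeta_j-y_j^0$ is centered given $\eta^{(j)}$ for $j<\ell$, and $\eta^{(j)}$ determines $\zeta_l$ for $l>j$. So these partial sums are uncorrelated, with variances $\kappa_j^0$ per site. The martingale central limit theorem gives $\sqrt N\,\delta(N\cdot)\Rightarrow\hh(\cdot,0)$, and Burkholder's inequality bounds all moments of the supremum.

Substituting $n=N(h^0+\delta)$ into \eqref{eq:feet} gives the exact equations
\begin{equation}\label{eq:exactS}
S_j^N+\sum_mM_{jm}\big[\mathcal Z_m(\Theta_m+S_m^N)-\mathcal Z_m(\Theta_m)\big]=\sum_mM_{jm}\big(\delta_m(a_j)-\delta_m(a_m)\big),
\end{equation}
where $\Theta=\Theta(a_0/N,t)$. They imply $|S^N|\le C\sup|\delta|$. By the implicit function theorem, $S^N$ and the $a_j/N-u_j$ are smooth functions of the differences $\delta(a_j)-\delta(a_m)$, vanishing at zero. The linearization of \eqref{eq:exactS} is \eqref{eq:S}.

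It remains to see the independence in (i). Consider the last $L$ walking moves before a foot $a_j$. During these moves the chain $\omega$, observed at the $j$-slots, approaches its stationary law up to an error $O(e^{-cL})+o(1)$. During these moves and the following word, $\sqrt N\delta$ changes by $o(1)$. Use the Markov property and let $L\to\infty$ after $N\to\infty$. We find that the states $\omega_{a_j}$ and the symbols following the feet are asymptotically independent for different $j$. They are also asymptotically independent of the Gaussian limit, and they have the frozen laws. This proves (i).

For (ii), expand $S^N$ to second order in the differences of $\delta$. The limit of $\tilde n_k$ is centered, so by (i) the second-order term does not contribute. For the linear term we need the limit of $\E[\tilde n_k\,N(\delta(a_j)-\delta(a_k))]$.

Suppose that $j>k$. The difference is known at time $a_k$ and has size $\sqrt N$. By Lemmas \ref{lem:geo} and \ref{lem:word}, the conditional mean of $\tilde n_k$ at that time is $O(m_k^C/N)$. So the limit is $0$.

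Suppose that $j<k$, and let $a'$ be the $(m_k+L)$-th $k$-slot after $a_k$. Decompose $N(\delta(a_j)-\delta(a'))$ by \eqref{eq:mart}. The martingale part is orthogonal to $\tilde n_k$ by optional stopping. The terms $\mathfrak d$ and $\mathfrak g(\cdot,\omega_{a_j})$ contribute $o(1)$, and $\mathfrak g(\cdot,\omega_{a'})$ contributes $O(e^{-cL})+o(1)$. The remaining piece $N(\delta(a')-\delta(a_k))$ is computed under the frozen law. After multiplication by $1+y^0M$, only its $k$-th component is correlated with $\tilde n_k$ in the limit $L\to\infty$. Their covariance tends to
\[
E^{\rm P}[m_k]\sum_{i\ge0}\operatorname{Cov}(\zeta_k(0),\zeta_k(i))=\tfrac12(V_k+V_k')E^{\rm P}[m_k].
\]
So the linear term responds as the solution of \eqref{eq:S} does to a jump of $B_k$ of this size, placed just to the right of $u_k$. By \eqref{eq:chi} this gives (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:first}}
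Apply Theorem \ref{thm:all} to the indicators of slots and sum over $x$. This gives $\E[n(x,s)]=Nh+\tilde h+O(1/N)$ with a smooth function $\tilde h$. Inside a block, $Nh^N-n$ is determined by the block and is $O(b)$. So \eqref{eq:h1} follows from \eqref{eq:LLN}, with a smooth $h^{(1)}$. The convergence is uniform over bounded families of test functions.

Fix $k$. Let $F$ be smooth and zero near $+\infty$, with $F'\in C_c^\infty(\R)$. Put $H(\alpha)=-\int_\alpha^\infty F\,(y_k^0)'$ and $\Theta^N=u\one-Mh^N-t\mathbf c$. We compare
\begin{align*}
\mathcal C&=\frac1N\sum_i\big[F(\alpha_i)\tilde\zeta(i)+H(\alpha_i)\big],\\
\mathcal A_t&=\int F(u_k)\big(dh_k^N-y_k\,d\Theta_k^N\big)+\int H(u_k)\,d\Theta_k^N .
\end{align*}
The sum and the integrals, which are taken in $u$, all start from the $k$-slot with a fixed initial label, far in the empty region on the left. The variable $\mathcal C$ does not depend on time. Since $y_k=y_k^0(u_k)$ and $H'=F\,(y_k^0)'$, integration by parts gives
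\begin{equation}\label{eq:At}
\mathcal A_t=\text{const}-\int F'(u_k)\,[(1+yM)(h^N-h)]_k\,du_k ,
\end{equation}
with a deterministic constant independent of $t$.

We next evaluate $\mathcal A_t$ block by block with the midpoint rule. By \eqref{eq:LLN} the total error is $O(N^{-2})$ in expectation. Let $\tilde u$ be the value of $u_k$ at the midpoint $(a_0+b/2)/N$ of a block. Across the block, $Nh_k^N$ increases by $\sum_i\zeta_k(i)$ and $N\Theta_k^N$ increases by $m_k$. So the contribution of the slot $i$ to $N(\mathcal A_t-\mathcal C)$ is
\begin{equation}\label{eq:slotterm}
\big(F(\tilde u)-F(\alpha_i)\big)\tilde\zeta(i)+\int_{\tilde u}^{\alpha_i}\big(F(\tilde u)-F(\alpha)\big)(y_k^0)'(\alpha)\,d\alpha .
\end{equation}
Write $\sigma_k^0$, $G^0$ and $F'$ for the values at $u_k$. Then
\[
\tilde u-\alpha_i=-\frac{S_k^N}{\sigma_k^0}+\frac{b\,\sigma_k}{2N\sigma_k^0}-\Big(\alpha_i-\frac{a_k}N\Big)+\text{terms of second order}.
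\]
The terms of second order are quadratic in the fluctuations of Lemma \ref{lem:disp} (i), up to $o(1/N)$ in every $L^r$. When multiplied by $N\tilde n_k$, they have vanishing expectation in the limit. The same holds for the second-order Taylor terms of $F$.

For $k<\ell$, the position $\alpha_i$ is known before $\zeta_k(i)$ is read. For $k=\ell$ it equals $a_\ell/N$. So the term $\alpha_i-a_k/N$ does not contribute either.

To treat the term with $b$, consider a block under the Palm measure. Let $\Delta\xi$ and $\Delta n$ be the increments across it, and put $\tilde n=\Delta n-y\Delta\xi$. From $\Delta\xi=b\one-M\Delta n$ we get $\Delta\xi=b\sigma-G\tilde n$. The variable $\tilde n_k$ is uncorrelated with $\Delta\xi_k=m_k$ and with $\tilde n_l$ for $l\ne k$. Hence
\[
E^{\rm P}[m_k]=\sigma_k/\sigma_\ell,\qquad \sigma_kE^{\rm P}[b\,\tilde n_k]=G_{kk}V_k'\,E^{\rm P}[m_k].
\]
The integral in \eqref{eq:slotterm} equals $-\frac12F'\,(y_k^0)'\,(\tilde u-\alpha_i)^2$ to leading order. Per unit of $u_k$ there are on average $N\sigma_k^0$ $k$-slots. Summing \eqref{eq:slotterm} and using Lemma \ref{lem:disp}, we obtain
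\[
N\,\E[\mathcal A_t-\mathcal C]\to\int F'(u_k)\Big[-\frac{V_k+V_k'}2\Sigma_{kk}(u_k+)+\frac{V_k'}2G_{kk}-\frac{\partial_uy_k}{2\sigma_k}\Gamma_{kk}\Big]du_k .
\]

We simplify the bracket. Since $G\Upsilon=G^0$ and $\Upsilon_{kk}(u_k)=1$, formula \eqref{eq:Sigma} gives
\[
\Sigma_{kk}(u_k+)-\Sigma_{kk}(u_k-)=G_{kk}-G_{kk}^0 .
\]
Moreover $(V_k-V_k')\Sigma_{kk}(u_k-)=0$, because $V_k=V_k'$ for $k<\ell$, and $\Sigma$ vanishes to the left of $u_\ell$. So the first two terms in the bracket add up to $-V_k\bar\Sigma_{kk}+\frac12V_k'G_{kk}^0$. The term $\frac12V_k'G^0_{kk}$ depends only on $u_k$.

Comparing with \eqref{eq:At}, we see that the integral of \eqref{eq:invariant} against $F'(u_k)\,du_k$ does not depend on $t$. Since $F'$ is arbitrary, \eqref{eq:invariant} is a function of $u_k$ alone. By \eqref{eq:Dk},
\[
D_k[(1+yM)h^{(1)}]_k=-[(1+yM)\jj^{(1)}]_k .
\]
By \eqref{eq:hess} this is \eqref{eq:pde}. \qed

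\subsection{Proof of Corollary \ref{cor:NS}}
By \eqref{eq:Sigma} and the ordering of the $u_k$, we have $\bar\Sigma_{kl}=\frac12G_{kl}\sgn(l-k)+\Pi_{kl}$, where
\[
\Pi_{kl}=\frac12\sum_jG_{kj}\big(\sgn(l-k)-\sgn(l-j)\big)\big(y_j^0(u_j)-y_j^0(u_l)\big)G^0_{jl}(u_l).
\]
Since $v_1<\dots<v_\ell$, the terms $\frac12G_{kl}\sgn(l-k)$ produce exactly $\jj^{\rm NS}$ in \eqref{eq:j1}. So $\jj^{\rm mem}$ is given by \eqref{eq:j1} with $\Lambda_{kl}$ replaced by
\[
\Lambda_{kl}^{\rm mem}=\kappa_l\Pi_{kl}\,\partial_uy_k+\kappa_k\Pi_{lk}\,\partial_uy_l+\Gamma_{kl}\,\partial_uy_k\,\partial_uy_l .
\]
By \eqref{eq:macro}, $u_1-u_\ell\le Ct$. Hence $|\Gamma_{kl}|\le Ct$ and $|\Pi_{kl}|\le Ct\sup_{[u_\ell,u_1]}|p'|$, and (i) follows.

For (ii), note that $\jj^{\rm mem}=0$ for $u\le0$. So it suffices to find a point where $\jj^{\rm mem}\ne0$. By \eqref{eq:Y}, $Y_1$ and $Y_2$ have positive derivatives on $(0,1/2)$.

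Let $\ell=2$. Choose $p<1/2$ and points $u_2<u_1$ such that $0<p<p(u_1)=p(u_2)$ on $(u_2,u_1)$ and $p'(u_1)p'(u_2)\ne0$. By \eqref{eq:macro} these are the points $u_2(u,t)$ and $u_1(u,t)$ for some $(u,t)$. Here $\Pi_{12}=\Pi_{21}=0$, and
\[
\Gamma_{12}=-G_{12}^2\sum_m\int_{u_2}^{u_1}\Upsilon_{1m}\Upsilon_{2m}\,\kappa_m^0\,d\alpha<0,
\]
since all entries of $\Upsilon$ are positive on $(u_2,u_1)$. So $\Lambda_{12}^{\rm mem}\ne0$, and $\jj^{\rm mem}\ne0$.

Let $\ell\ge3$. Choose $p<1/2$ with $p'(1)=0$, and with $p>0$ and $p'<0$ on $(1,6)$. Put $t=\int_{-1}^1\sigma_2^0$. By \eqref{eq:macro} there is a point $u$ with $u_3=-1$ and $u_2=1$. Since $\sigma_1^0\ge1/2$, we have $1<u_1\le5$ and $u\le7$. At this point $\kappa_l=\partial_uy_l=0$ for $l\ge3$, and $\partial_uy_2=0$. So only the pair $\{1,2\}$ contributes to $\jj^{\rm mem}$, and
\[
\Lambda_{12}^{\rm mem}=-\kappa_2\,\partial_uy_1\sum_{j\ge3}G_{1j}\,y_j^0(1)\,G^0_{j2}(1)\ne0 .
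\]
The time $t$ does not depend on $\ell$. Taking $\ell>7/t$, we obtain the case $\ell=\infty$ from Remark \ref{rem:infty}. \qed

\end{document}
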